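\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[GWP and polynomial growth for 2D Benjamin-Ono]{Global well-posedness for the two-dimensional Benjamin-Ono equation below the ground state mass and polynomial growth of higher Sobolev norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

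\begin{abstract}
We study the two-dimensional Benjamin-Ono (Shrira) equation on $\R^2$. It is mass-critical, and its energy space $H^{1/2}$ lies a full derivative below the known local theory. Combining modified energies with a bilinear smoothing estimate for the nonlinear flow, we prove the following:
\begin{itemize}
\item The equation is globally well-posed in $H^s(\R^2)$, $s>\frac32$, for all data whose mass is less than that of the ground state.
\item For data of any size, a solution can be continued as long as its $H^{1/2}$-norm stays bounded.
\end{itemize}
Below the ground state mass, the $H^s$-norm grows at most polynomially in time.
\end{abstract}

\maketitle

\section{Introduction}

For real-valued $u=u(t,x,y)$, we study the Cauchy problem
\begin{equation}\tag{CP}
\partial_tu-\partial_x|\nabla|u+\tfrac12\partial_x(u^2)=0,\qquad u(t=0)=u_0\in H^s(\R^2)
\end{equation}
for the two-dimensional Benjamin-Ono equation. It goes back to Shrira \cite{Shrira} and describes long waves in boundary layer flows, see also \cite{PS}. It is obtained from the Zakharov-Kuznetsov equation (ZK) by replacing $-\Delta$ with $|\nabla|=(-\Delta)^{1/2}$.

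Smooth solutions conserve the mass and the energy,
\[ \int_{\R^2}u^2\qquad\text{and}\qquad \int_{\R^2}\tfrac12\big||\nabla|^{\frac12}u\big|^2-\tfrac16u^3 . \]
Let $Q$ be the positive radial ground state of $|\nabla|Q+Q=\frac12Q^2$. It optimizes the Gagliardo-Nirenberg inequality (see \cite{FLS}), which reads
\begin{equation}\label{GN}
\|v\|_{L^3}^3\le3\|Q\|_{L^2}^{-1}\,\|v\|_{L^2}\big\||\nabla|^{\frac12}v\big\|_{L^2}^2 .
\end{equation}
Hence a solution with $\|u_0\|_{L^2}<\|Q\|_{L^2}$ is bounded in $H^{1/2}$ for as long as it exists.

Let us recall how the theory has developed. The energy method gives local well-posedness for $s>2$. Hickman, Linares, Ria\~no, Rogers, and Wright \cite{HLRRW} reached $s>\frac53$ and showed that the data-to-solution map is not $C^2$. Schippa \cite{Schippa} then lowered the threshold to $s>\frac32$, which is the best result known to us. With $|\nabla|^a$ in place of $|\nabla|$ his threshold is $s>\frac52-a$, and this yields global solutions for $a>\frac53$, far from the case $a=1$. Afterwards, Ria\~no, Roudenko, and Yang \cite{RRY} gave numerical evidence for the conjecture that all solutions of (CP) with $\|u_0\|_{L^2}<\|Q\|_{L^2}$ are global. Their analytical result is conditional on a local theory in $H^{1/2}$. To our knowledge, global existence of strong solutions has remained open even for small data in $H^\infty$.

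Our starting point is the work of Nowicki-Koth \cite{NK} on generalized ZK equations. There, increments of modified energies \cite{CKSTT} and of higher norms \cite{Bourgain, Staffilani} gain a power of the frequency because each interaction admits one of three tools: a bilinear smoothing estimate for waves with different $x$-velocities (going back to \cite{MP}), an $L^4$-type estimate that improves away from the zeros of the Hessian of the phase, or a lower bound for the resonance function. The gain is then iterated to obtain global existence and polynomial bounds. We carry this scheme over to the quasilinear problem (CP). The outcome is

\begin{theorem}\label{GWP}
Let $s>\frac32$, and let $u_0\in H^s(\R^2)$ satisfy $\|u_0\|_{L^2}<\|Q\|_{L^2}$. Then the local solution of $\mathrm{(CP)}$ extends to a global solution $u\in C(\R,H^s(\R^2))$, which depends continuously on $u_0$ on compact time intervals. Moreover,
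\[ \|u(t)\|_{H^s}\le C(u_0,s)(1+|t|)^{\gamma(s)}\qquad(t\in\R), \]
with an exponent that depends only on $s$.
\end{theorem}

This is a consequence of

\begin{theorem}\label{apriori}
For every $s\ge\frac12$ there are $C(s),\gamma(s)<\infty$ such that every solution $u\in C([0,T],H^\infty(\R^2))$ of $\mathrm{(CP)}$ satisfies
\[ \sup_{[0,T]}\|u(t)\|_{H^s}\le C(s)\Big(1+T+\|u_0\|_{H^s}+\sup_{[0,T]}\|u(t)\|_{H^{1/2}}\Big)^{\gamma(s)}. \]
In particular, an $H^s$-solution with $s>\frac32$ and finite maximal lifespan is unbounded in $H^{1/2}$.
\end{theorem}

Two obstacles have to be overcome. First, since the dispersion is weak, resonant interactions require a nonlinear Loomis-Whitney inequality, as in \cite{BHHT, Kinoshita}. As Kinoshita \cite{Kinoshita} found for ZK, this inequality degenerates along a family of resonances. We determine that family explicitly and construct equivalent Sobolev norms that are exactly conserved by it. This resembles the search for extra invariants of resonant triads in wave turbulence \cite{Balk}.

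Second, a solution behaves like a free wave only on short frequency-dependent time intervals (cf.\ \cite{KT, IKT}), and summing the bilinear smoothing estimate over these intervals loses too much. We therefore prove the estimate for the solution itself. Bootstrapping translation-invariant bilinear bounds through density-flux identities is an idea of Ifrim and Tataru \cite{IT}, building on \cite{PV}. Here it is combined with Kato's smoothing argument \cite{Kato} along curves, applied to the new weights.

\section{Preliminaries}

\subsection{Notation}

Frequencies are written $k=(\xi,\eta)=|k|(\cos\theta,\sin\theta)$, and a Fourier multiplier is denoted by its symbol. With $\phi(k)=\xi|k|$ and $\Lc=\partial_t-i\phi$, the equation becomes $\Lc u=-\frac12\partial_x(u^2)$. We have
\[ \nabla\phi=|k|(1+\cos^2\theta,\ \cos\theta\sin\theta),\qquad\det\nabla^2\phi=3\cos^2\theta-1, \]
and we put $c=\partial_\xi\phi\in[|k|,2|k|]$. The two lines $3\cos^2\theta=1$ form the set $\Pi$. A frequency is \emph{elliptic} if $3\cos^2\theta>1$ and \emph{hyperbolic} if $3\cos^2\theta<1$. We write $u_N=P_Nu$, $N\in2^{\mathbb N_0}$, for the usual inhomogeneous Littlewood-Paley pieces.

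A \emph{triple} is a point $(k_1,k_2,k_3)$ with $k_1+k_2+k_3=0$. On triples we define
\[ R=\sum_i\phi(k_i),\qquad D=\sum_i\nabla\phi(k_i)\wedge\nabla\phi(k_{i+1}),\qquad\zeta=\max_i|\cos\theta_i|, \]
with indices modulo $3$. Note that $|R|+|D|\les\max|k_i|\min|k_i|$. For a function $m$ on triples, $T_m(v_2,v_3)$ is the bilinear operator with symbol $m$, and
\[ \Lambda_m(v_1,v_2,v_3)=\iint v_1\,T_m(v_2,v_3)\ \mathrm d(x,y)\,\mathrm dt, \]
taken over the time interval under consideration. We also use
\[ \rho[v](t,x)=\|v(t,x,\cdot)\|_{L^2_y}^2,\qquad\omega_L(x)=L\langle Lx\rangle^{-\frac32}. \]

We fix sufficiently small absolute constants $0<\eps\ll\beta\ll\delta\ll1$ and set
\[ \nu=\tfrac12+\beta,\qquad\alpha=\tfrac34-\beta,\qquad p=2+\eps . \]
The notation $X\lea Y$ means $X\les N^{C\eps}Y$, where $C$ is independent of $\eps$ and $N$ is the largest dyadic parameter present.

\subsection{Function spaces}

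Let $I$ be an interval with $|I|\le1$. The norm of $v$ in $V^q(I)$ is $\|v\|_{L^\infty L^2}$ plus the $q$-variation of $t\mapsto e^{-it\phi}v(t)\in L^2$. Let $\|v\|_X=\sum_LL^{1/2}\|Q_Lv\|_{L^2}$, where $Q_L$ localizes smoothly to $\langle\tau-\phi\rangle\sim L$. We use three standard facts, see \cite{HHK}.

\begin{enumerate}
\item[(F1)] Elements of $X$ are integrable superpositions of modulated free waves, so estimates for free waves transfer to $X$. Moreover, $\|Q_{\ge L}(1_Iv)\|_{L^2}\les L^{-1/p}\|v\|_{V^p(I)}$. Hence $\|Q_{\le N^{100}}(1_Iv)\|_X\lea\|v\|_{V^p(I)}$, and the remaining part is negligible by Bernstein's inequality at frequencies $\les N$. Thus the estimates below pass from $X$ to $V^p(I)$, with $\lea$ in place of $\les$.
\item[(F2)] A continuous $v\in V^2(I)$ is a sum of atoms $\sum_j1_{I_j}e^{it\phi}g_j$, with disjoint intervals $I_j$ and $\sum_j\|g_j\|_{L^2}^p\le1$. The coefficients have $\ell^1$-norm $\les\|v\|_{V^2(I)}$.
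\item[(F3)] The $V^2(I)$-norm of the Duhamel integral of $f$ is $\les\sup|\int_I\langle f,v\rangle\,\mathrm dt|$, the supremum being over $\|v\|_{V^2(I)}\le1$.
\end{enumerate}

\section{Resonances and Strichartz-type estimates}

\subsection{The degenerate resonances}

Let $\Zc$ be the closure of the set of non-collinear triples with $R=D=0$. If $|k_1|\ge|k_2|\ge|k_3|>0$, we call the triple \emph{ordered}, and $(\theta_1,\theta_3,|k_3|/|k_1|)$ is its \emph{shape}. Let $d$ be $|k_1|$ times the distance from this shape to the shapes of ordered triples in $\Zc$. For other triples $d$ is defined by reordering. The Euclidean distance to $\Zc$ is $O(d)$.

\begin{prop}\label{geometry}
\begin{enumerate}
\item[a)] Ordered triples satisfy $|R|+|D|\gtrsim\zeta\,|k_3|\,d$.
\item[b)] There is a $1$-homogeneous Lipschitz map $\Gamma$ from $\{\xi>0\}\cup\{0\}$ into a sector $\{\xi\gtrsim|k|\}$, vanishing outside the hyperbolic region, such that $\Zc$ is the closure of the set of permutations of
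\[ \pm(k,\,-k-\Gamma k,\,\Gamma k),\qquad k\text{ hyperbolic},\ \xi>0 . \]
For such $k$, the frequency $k+\Gamma k$ is elliptic, and
\[ \dist(k,\Pi)\sim\dist(k+\Gamma k,\Pi)\sim|\Gamma k|,\qquad|\nabla\phi(k+\Gamma k)-\nabla\phi(\Gamma k)|\gtrsim|k|. \]
If $\xi\ll|k|$, then $\Gamma k$ is elliptic. The map $k\mapsto k+\Gamma k$ is bi-Lipschitz on thin hyperbolic sectors adjacent to $\Pi$.
\item[c)] The Lipschitz constants of the iterates $\Gamma^j$ decay exponentially. The function $\Phi=\phi+\phi\circ\Gamma$ satisfies $\Phi(k)\sim|k|^2$ and $\Phi\circ\Gamma\le\Phi$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) \underline{Parametrization of $R=0$}: In complex notation $\nabla\phi=\frac12(3|k|+k^2/|k|)$. Hence $D\ne0$ for equilateral triples. Consider any other non-collinear triple as a triangle of perimeter $2$ with angles $A_i$. Then $t_i=\tan\frac{A_i}2$ satisfy $t_1t_2+t_2t_3+t_3t_1=1$. Put
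\[ e=t_1+t_2+t_3,\qquad e_3=t_1t_2t_3,\qquad q_i=e-t_i,\qquad\kappa=(e^2-3)^{-\frac12}. \]
The sides are $r_i=t_iq_i=1-t_{i+1}t_{i+2}$. The formulas
\begin{equation}\label{param}
|k_i|=r_i,\qquad\cos\theta_i=\kappa\frac{t_{i+1}-t_{i+2}}{q_i},\qquad\sin\theta_i=\kappa\Big(e-\frac2{q_i}\Big)
\end{equation}
define a triple with $\sum r_ik_i=(0,-2e_3/\kappa)$ and $k_i\wedge k_{i+1}=-2e_3$. Now $R$ is the first component of $\sum r_ik_i$. So, up to reflections in the axes, \eqref{param} is the only resonant position of the triangle, and the derivative of $R$ under rotations is $2e_3/\kappa$ there.

Let $z=4e_3/(e-e_3)$ and $d_i=t_i(t_{i+1}-t_{i+2})$. Then
\[ \sum\cos A_i=1+z,\qquad\sum d_i^2=2-6ee_3,\qquad\sum d_i^2/q_i=e+9e_3-ze(e^2+1). \]
The complex formula for $\nabla\phi$ gives $4D=4e_3\sum\cos A_i-6\kappa^2\sum d_i^2(e-2/q_i)$, that is,
\begin{equation}\label{Dformula}
D=\frac{6e_3\kappa^2(6+e^2)}{e-e_3}\big(g(e)-e_3\big),\qquad g(e)=\frac{e(6-e^2)}{3(6+e^2)} .
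\end{equation}

(ii) \underline{The curve $D=0$}: By \eqref{Dformula}, the $t_i$ must be the roots of
\[ P(t)=t^3-et^2+t-g(e),\qquad\sqrt3<e\le\sqrt6 . \]
Real roots of $P$ are nonnegative. A double root $t$ forces $e=(1+3t^2)/(2t)$ and $e_3=t(1-t^2)/2$, and then $e_3=g(e)$ becomes
\begin{equation}\label{double}
(3t^2-1)^2(3t^4+6t^2-1)=0 .
\end{equation}
So the only double root is $t_*=(2/\sqrt3-1)^{1/2}=0.393\ldots$, which occurs at $e_*=(2\sqrt3)^{1/2}$. On $[e_*,\sqrt6]$ the function
\[ -g'(e)=\frac{e^4+24e^2-36}{3(e^2+6)^2} \]
increases from a value above $\frac15$ to $\frac13$, whereas $t_*^2<\frac16$. At $e=e_*$, the point $t_*$ is a local maximum of $P$, and $\partial_eP=-(t_*^2+g')>0$ there. Hence $P$ has three real roots $t_1>t_2\ge t_3$ exactly for $e\in[e_*,\sqrt6]$. At $e=\sqrt6$ they are $(\sqrt6\pm\sqrt2)/2$ and $0$.

We have $P'(t_i)\,t_i'=t_i^2+g'$. At a zero of $t_2^2+g'$ we would have $t_2'=0$, so this function would be strictly decreasing there. As it starts out negative, it stays negative. Thus
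\begin{equation}\label{order}
t_3^2\le t_2^2<-g'\le\tfrac13<t_1^2 .
\end{equation}
Consequently $t_1$ and $t_2$ increase, $t_3$ decreases, and $t_1>1.07$, $t_2<0.52$. Also $r_3\sim t_3\sim6-e^2$. Since $t_*$ is a simple zero in \eqref{double}, the curve $e_3=g(e)$ is regular at $e_*$ and crosses $t_2=t_3$ transversally.

(iii) \underline{The angles along the curve}: Differentiating $\sin\theta_i$ in \eqref{param} and using $(3t_i-e)P'(t_i)=9g-e+2(e^2-3)t_i$, we find
\[ \tfrac12(t_1-t_2)(t_1-t_3)(t_2-t_3)\,\theta_i'=h_i:=\frac{1-g'}{q_i}-t_i-\frac{2e}{6+e^2}. \]
For $\{i,j,l\}=\{1,2,3\}$ we have $q_iq_j=1+t_l^2$, and hence
\[ h_i-h_j=-(t_i-t_j)\frac{t_l^2+g'}{1+t_l^2},\qquad h_1+h_2+h_3=\frac{e^4-3e^2+18}{e(e^2+3)(e^2+6)}>0 . \]
By \eqref{order}, $h_1>h_3\ge h_2$. Therefore $h_1>0$ and $|h_3|\le h_1$. At $e_*$, the quantity $\cos\theta_1=\kappa(t_2-t_3)/q_1$ is a regular parameter. So $\theta_1$ is a regular parameter on the whole closed arc, $\cos\theta_1$ runs monotonically from $0$ to $1/\sqrt3$, and
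\begin{equation}\label{slope}
|\mathrm d\theta_3/\mathrm d\theta_1|\le1 .
\end{equation}
We define $\Gamma k_1=k_3$ and extend by homogeneity, by reflection in $\eta$, and by zero. Note that $\cos\theta_3\gtrsim1$. Next,
\[ 3\cos^2\theta_2-1=\kappa^2(6-e^2)\Big(1-\frac{4e}{(6+e^2)\,t_2q_2^2}\Big). \]
Since $t_2\le e/3$, the quantity $t_2q_2^2$ increases. It is therefore at least $1/(3t_*)>2/\sqrt6\ge4e/(6+e^2)$, so that $3\cos^2\theta_2-1\sim6-e^2$. Thus $k_2$ is elliptic and $\theta_2'\ne0$ at $e=\sqrt6$. At $e_*$ we have $|\cos\theta_3|=|\cos\theta_2|$, so $k_3$ is elliptic there. Finally, $\sin\theta_2,\sin\theta_3>0$ and $\cos\theta_2<0<\cos\theta_3$, whence $|\partial_\eta\phi(k_2)-\partial_\eta\phi(k_3)|\gtrsim1$. This proves b).

(iv) \underline{Proof of a)}: Put $r=|k_3|/|k_1|$. The functions $\widetilde R=R/(|k_1||k_3|)$ and $\widetilde D=D/(|k_1||k_3|)$ are smooth on the compact closure of the set of shapes, including $r=0$. The non-collinear resonant shapes with $r=0$ are given by \eqref{param} with $t_3=0$. So the non-collinear common zeros are the arc above and its reflections. By (i) and (ii), $\mathrm d\widetilde R$ and $\mathrm d\widetilde D$ are independent there, and the arcs meet the boundary transversally.

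On collinear shapes $\widetilde R=2(1-r)\cos\theta_1$ with $r\le\frac12$, so the remaining zeros are those with $\zeta=0$. Near them, with $x_i=\cos\theta_i$,
\[ \widetilde R=x_1+(2r-1)x_3+O(\zeta^2),\qquad\pm\widetilde D=x_1+x_3+O(\zeta^2). \]
Hence $|\widetilde R|+|\widetilde D|\gtrsim\zeta$ there, and a) follows by compactness.

(v) \underline{Proof of c)}: In polar frames the differential of $\Gamma$ is bounded and triangular. By \eqref{slope}, its diagonal entries have modulus at most $\max r_3/r_1<1$. This gives the first claim.

Outside the hyperbolic region $\Phi=\phi\sim|k|^2$. On the arc, $\Phi(k_1)=|\phi(k_2)|=\kappa(t_1-t_3)t_2r_2$, and $1\le\kappa(t_1-t_3)\le2/\sqrt3$. Since $t_1\ge2t_2$, we have $r_1^2\ge1-2t_2t_3\ge r_2$. Moreover, $r_2$ increases and $r_3$ decreases from the common value $1/\sqrt3$. Thus
\[ t_*/\sqrt3\le\Phi(k_1)\le\tfrac23|k_1|^2 . \]
If $k_3$ is hyperbolic, homogeneity yields $\Phi(k_3)\le\frac23r_3^2\le\frac29<t_*/\sqrt3$. Otherwise $\Phi(k_3)=\phi(k_3)\le\Phi(k_1)$.
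\end{proof}

\subsection{Linear, bilinear and trilinear estimates}

We begin with the counterparts of the bilinear smoothing estimate and the Hessian-weighted $L^4$-estimate used in \cite{MP, NK}. The first one is contained in \cite{Schippa}.

\begin{lemma}\label{strichartz}
Let $v,w$ have frequencies $\sim N$ and $\les K$, respectively. Then
\begin{align}
\|vw\|_{L^2}&\les(K/N)^{\frac12}\|v\|_X\|w\|_X\qquad\text{if }K\ll N,\label{bil}\\
\|v\|_{L^4}&\les\min(\vartheta^{-\frac18},N^{\frac1{12}})\|v\|_X,\label{L4}
\end{align}
where $\vartheta$ is the angular distance from the frequency support of $v$ to $\Pi$.
\end{lemma}

\begin{proof}
Estimate \eqref{bil} follows from Cauchy-Schwarz, since the values of $c$ on the two supports differ by $\gtrsim N$.

For \eqref{L4}, it suffices to treat free waves on a unit time interval, with $N\gg1$. Decompose smoothly into sectors at dyadic angular distance $\vartheta\ge N^{-2/3}$ from $\Pi$ and innermost sectors of width $N^{-2/3}$. After rescaling to $|k|\sim1$ we have $|t|\le N^2$. By $TT^*$ it is enough to bound the kernel by $|t|^{-1}\vartheta^{-1/2}$, with $\vartheta=N^{-2/3}$ for the innermost sectors.

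For $\vartheta\sim1$ this is nondegenerate stationary phase. Near $\Pi$, the phase $r^2\cos\theta+rz\cdot e^{i\theta}$ is nondegenerate in $r$. Stationary phase in $r$ gives a factor $|t|^{-1/2}$ and an integral in $\theta$, with an amplitude of bounded variation and the phase $\Psi=-(z\cdot e^{i\theta})^2/(4\cos\theta)$. On a dyadic sector, $|\det\nabla^2\phi|\sim\vartheta$ implies $|\Psi'|+|\Psi''|\gtrsim\vartheta$, and van der Corput's lemma gives $|t\vartheta|^{-1/2}$. On an innermost sector the integral is trivially $\les N^{-2/3}\le|t|^{-1/2}N^{1/3}$.
\end{proof}

We also need the following case of Duncan's algebraic Brascamp-Lieb inequality \cite{Duncan}. Let $\Sigma$ be an open subset of the regular part of a three-dimensional algebraic variety in $\R^n$, and let $B_1,B_2,B_3:\R^n\to\R^2$ be linear. Let $\mathrm{BL}(z)$ be the best constant in $\int_{T_z\Sigma}\prod g_j\circ B_j\le\mathrm{BL}(z)\prod\|g_j\|_{L^2}$. Then
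\[ \int_\Sigma\prod_jg_j(B_jz)\,\frac{\mathrm d\sigma(z)}{\mathrm{BL}(z)}\les\prod_j\|g_j\|_{L^2}\qquad(g_j\ge0), \]
with a constant depending only on $n$ and the degree.

We apply this to the set $\{r_i^2=|k_i|^2,\ \sum\xi_ir_i=\tau,\ r_i>0,\ D\ne0\}\subset\R^7$ and the maps $B_j=k_j$. A linear change of variables sends $\nabla\phi(k_1)-\nabla\phi(k_3)$ and $\nabla\phi(k_2)-\nabla\phi(k_3)$ to the unit vectors. The classical Loomis-Whitney inequality then shows that the linearized constant, for the measure $\delta_0(R-\tau)\,\mathrm dk_1\mathrm dk_2$, is $\les|D|^{-1/2}$. Hence, uniformly in $\tau$,
\begin{equation}\label{LW}
\int|D|^{\frac12}\,\delta_0(R-\tau)\prod_jg_j(k_j)\ \mathrm dk_1\mathrm dk_2\les\prod_j\|g_j\|_{L^2}.
\end{equation}

\begin{prop}\label{trilinear}
Let $K\les N$ and $|I|\les N^{-1/2}$. Let $v_1,v_2,v_3$ have dyadic frequencies $\sim N,N,K$ and norm at most $1$ in $V^p(I)$. Write $\Lambda_m=\Lambda_m(v_1,v_2,v_3)$.
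\begin{enumerate}
\item[a)] If $|m|\le|D|^{1/2}$, then $|\Lambda_m|\lea1$.
\item[b)] If $K>1$ and $|m|\le\zeta1_{\{d\gtrsim\ell\}}$, then
\[ |\Lambda_m|\lea(K\ell)^{-\frac12}(N/K)^{\frac18}N^{\frac1{12}}+(NK)^{-\frac12}N^{\frac16}. \]
\item[c)] If $|m|\le\zeta$, then $|\Lambda_m|\lea N^{-\frac7{12}}(N/K)^{\frac5{16}}$.
\end{enumerate}
\end{prop}

\begin{proof}
By (F1) we may work in $X$, with nonnegative space-time Fourier transforms and $\|v_j\|_{L^2}\les N^{-1/4}$. We may also assume $N\gg1$. Part a) is \eqref{LW}.

b) By Proposition \ref{geometry} a), $|m|\les(K\ell)^{-1/2}(|R|+|D|)^{1/2}$. Where $|R|+|D|\gtrsim NK$, we may replace $\ell$ by $N$. The contribution of $|D|^{1/2}$ is covered by a). The factor $|R|^{1/2}$ is absorbed by the largest modulation, and it remains to bound the product of the other two functions in $L^2$. By \eqref{L4} this costs at most $N^{1/6}$, which settles the region $|R|+|D|\gtrsim NK$.

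In the region $|R|+|D|\ll NK$ we claim that the cost is $(N/K)^{1/8}N^{1/12}$. Let $K\ll N$. Pairs containing $v_3$ are handled by \eqref{bil}. Furthermore, $k_1$ or $k_2$ has distance $\gtrsim K$ from $\Pi$, since otherwise $k_3$ would be almost parallel to $k_1$ and $|R|\sim NK$. So \eqref{L4} applies to the pair $(v_1,v_2)$. If $K\sim N$, the triple is close to $\Zc$ or has $\zeta\ll1$. In both cases two of its frequencies have distance $\gtrsim N$ from $\Pi$, and \eqref{L4} applies to every pair.

c) For $K=1$ use \eqref{bil}. Otherwise let $\ell=N^{1/3}(N/K)^{5/8}\ll N$ and apply b) where $d\ge\ell$. Where $d<\ell$, the triple is within $O(\ell)$ of a permutation of some $\pm(k,-k-\Gamma k,\Gamma k)$. Fix the frequency corresponding to $k$. By Proposition \ref{geometry} b), the other two lie in $O(1)$ discs of radius $O(\ell)$, on which the gradient of $R$ has size $\sim N$. By Cauchy-Schwarz this part is $\les N^{-1/4}(\ell/N)^{1/2}$. Both bounds are of the claimed size.
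\end{proof}

The next lemma splits a product into a perturbative part and a part that is controlled by the densities $\rho$ alone.

\begin{lemma}\label{split}
Let $N\gg1$, $K\le N$, and $\ell=\min(K,N^{2\alpha}/K)$. There is a symbol $0\le\pi\le1$, equal to zero if $K>N^{19/20}$, with the following properties. For $v_2,v_3$ of frequencies $\sim N,K$, at each time,
\begin{equation}\label{split1}
\|T_\pi(v_2,v_3)\|_{L^2}^2\les\ell\int\rho[v_2]\,(\omega_\ell*\rho[v_3])\ \mathrm dx .
\end{equation}
In the setting of Proposition \ref{trilinear}, if $|m|\le\zeta$, then
\begin{equation}\label{split2}
|\Lambda_{(1-\pi)m}|\les K^{\frac12}N^{-1-\frac1{99}} .
\end{equation}
\end{lemma}

\begin{proof}
For $K\le N^\alpha$, take $\pi=1$ and use Bernstein's inequality in $y$. For $K>N^{19/20}$, Proposition \ref{trilinear} c) gives the bound $K^{1/2}N^{-1-1/12}(N/K)^{13/16}$, which suffices.

In the remaining range, let $(\psi_j)$ be a smooth tensor product partition of unity adapted to squares of side $\ell$. Let $\pi$ be the sum of those products $\psi_j(k_2)\psi_{j'}(k_3)$ whose support is within distance $\ell$ of $\Zc$. Proposition \ref{trilinear} b) gives \eqref{split2}, because
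\[ N^{\frac{29}{24}-\alpha}K^{-\frac58}+N^{\frac23}K^{-1}\les N^{-\frac1{96}+2\beta}. \]
As $K\ll N$, the relevant part of $\Zc$ is a finite union of Lipschitz graphs over $k_1$, by Proposition \ref{geometry} b). So the selected products $\psi_jv_2\cdot\psi_{j'}v_3$ are almost orthogonal. Each has squared norm $\les\ell\int\rho[\psi_jv_2]\rho[\psi_{j'}v_3]$. Now \eqref{split1} follows from the local Bessel inequality $\sum_j\rho[\psi_jv]\les\omega_\ell*\rho[v]$ and from $\omega_\ell*\omega_\ell\les\omega_\ell$.
\end{proof}

\subsection{Flux estimates}

Our weights will only be Lipschitz continuous. We use the elementary bound
\begin{equation}\label{crude}
\|[m,\psi(x)]\|_{L^2\to L^2}\les\|\partial_\xi m\|_{L^\infty}\|\widehat{\psi'}\|_{L^1}
\end{equation}
and its localized version, which is

\begin{lemma}\label{commutator}
Let $|m|+L|\partial_\xi m|\le1$, and let $W=W(x)$ be nondecreasing with values in $[0,1]$. Then
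\[ \omega_L*\rho[mv]\les\omega_L*\rho[v],\qquad\|[m,W]v\|_{L^2}^2\les L^{-1}\int W_x\,(\omega_L*\rho[v])\ \mathrm dx . \]
\end{lemma}

\begin{proof}
By scaling, $L=1$. Multiplication by $m$ is bounded on $H^1_\xi$. So $m$ is bounded on $L^2(\langle x\rangle^{a})$ for $|a|\le2$, and the first claim follows by translation. For the second, Minkowski's inequality reduces us to $W=1_{\{x>0\}}$. If $v$ is supported where $\pm x\sim r\ge1$, then \eqref{crude}, with a smooth cutoff at scale $r$, gives $\|[m,W]v\|_{L^2}\les r^{-1}\|v\|_{L^2}$. Dyadic summation yields $\|[m,W]v\|_{L^2}\les\|\langle x\rangle^{-3/4}v\|_{L^2}$.
\end{proof}

Let $N\gg1$, $0<V\les N$, $0<\lambda\le N^{19/20}$, and $\lambda'>0$. We denote by $\Wc_\pm$ the translation-invariant class of functions $W(t,x)$ with Fourier support in $\{|\tau|\le\lambda',\,|\xi|\le\lambda\}$ and
\[ 0\le W\le1,\qquad W_x\ge0,\qquad\pm(W_t-VW_x)\ge0 . \]
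In particular, $W_x\les\lambda$ and $|W_t|\les\lambda'$. We call $U$ \emph{slow} (sign $+$) or \emph{fast} (sign $-$) if, on its frequency support,
\[ 100\lambda\le|k|\le N^2,\qquad\pm(V-c(k))\ge N^{-2\delta}\max(N,|k|). \]
With $b=|c-V|^{1/2}$, the \emph{flux} of $U$ on a time interval $I$ is
\[ \Hc(U)=\sup_{W\in\Wc_\pm}\int_I\!\int|W_t-VW_x|\,\rho[U]+W_x\,\rho[bU]\ \mathrm dx\,\mathrm dt . \]

\begin{lemma}\label{flux}
Let $U$ be slow or fast. Then
\begin{equation}\label{flux1}
\Hc(U)\les\|U\|_{L^\infty L^2}^2+\sup_{W\in\Wc_\pm}\Big|\int_I\langle W\Lc U,U\rangle\,\mathrm dt\Big| .
\end{equation}
Moreover, $\Hc(U)\lea\|U\|_{V^2(I)}^2$, and $\|WU\|_{V^p(I)}\les\|U\|_{V^2(I)}$ for $W\in\Wc_\pm$.
\end{lemma}

\begin{proof}
For $k=(\xi,\eta)$ and $k'=(\xi',\eta)$ write
\[ V-\frac{\phi(k)-\phi(k')}{\xi-\xi'}=\pm b(k)b(k')\big(1+r(\xi,\xi',\eta)\big). \]
Then $r=0$ for $\xi=\xi'$. On each dyadic part of the support, after a cutoff to $|\xi-\xi'|\les\lambda$, the kernel of $r$ has a majorant that is independent of $\eta$ and has $L^1$-norm $\les N^{C\delta}\lambda/N$. Hence
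\begin{align*}
\frac{\mathrm d}{\mathrm dt}\langle WU,U'\rangle={}&\pm\big\langle|W_t-VW_x|U,U'\big\rangle\pm\langle W_xbU,bU'\rangle\\
&+\langle W\Lc U,U'\rangle+\langle WU,\Lc U'\rangle+\mathrm{Err}.
\end{align*}
Here $|\mathrm{Err}|$ is at most $N^{-1/30}$ times an average over $h,h'$ of
\[ \int W_x\,\rho[bU]^{\frac12}(x+h)\,\rho[bU']^{\frac12}(x+h')\,\mathrm dx . \]
Taking $U'=U$ and absorbing the error proves \eqref{flux1}. In particular $\Hc(U)\les\|U(0)\|_{L^2}^2$ for free waves, and (F1) gives the second claim.

Now let $U,U'$ be free waves, with $U'$ normalized and supported in the $\lambda$-neighborhood of the frequencies of $U$. Integrate the identity over $[t_1,t_2]$ and apply Cauchy-Schwarz. The squared increment of $e^{-it\phi}WU$ is then bounded by the mass of $[t_1,t_2]$ under a measure of total mass $\les\Hc(U)$. So $\|WU\|_{V^2}\les\|U(0)\|_{L^2}$, and (F2) gives the last claim.
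\end{proof}

Two flux bounds combine into a bilinear bound. The argument is a continuous form of the familiar chain-antichain inequality for partial orders.

\begin{lemma}\label{chain}
Let $\Omega=\lambda\lambda'\langle\lambda't\rangle^{-2}\langle\lambda x\rangle^{-2}$, and let $\varrho_\pm$ be finite nonnegative measures on the $(t,x)$-plane. Then
\[ \int\Omega*\varrho_+\ \mathrm d\varrho_-\les\Big(\sup_{W\in\Wc_+}\int W_t\,\mathrm d\varrho_+\Big)\Big(\sup_{W\in\Wc_-}\int W_x\,\mathrm d\varrho_-\Big). \]
\end{lemma}

\begin{proof}
Let $S$ be the first supremum. Choose an even Schwartz function $\psi\ge0$ of integral one, adapted to the scales $\lambda',\lambda$, with the Fourier support required above. Then $\psi*\Omega\sim\Omega$. Consider Lipschitz curves $t=\Theta(x)$ with $-1/V\le\Theta'\le0$. A fixed multiple of $\psi*\Omega*1_{\{t>\Theta(x)\}}$ belongs to $\Wc_+$. Therefore
\[ Z(t,x):=\sup_{\Theta(x)=t}\int_{-\infty}^x(\Omega*\varrho_+)(\Theta(x'),x')\,\mathrm dx'\les S . \]
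Continuing a curve with slope $0$ or $-1/V$ shows that $Z_x\ge\Omega*\varrho_+$ and $Z_t-VZ_x\le0$ as distributions. So $W=\psi*Z/(CS)$ lies in $\Wc_-$, and $\Omega*\varrho_+\les SW_x$.
\end{proof}

\section{Bilinear smoothing for solutions}

\subsection{Modified energies: setup and general arguments}

Let $f$ be an odd function which, for $\tau>0$, satisfies either
\begin{equation}\label{profiles}
f'(\tau)=\tau^{s-\frac12}\quad(s\ge\tfrac12)\qquad\text{or}\qquad f'(\tau)=\min\big((\tau/L^2)^{100/\eps},\,L^2/\tau\big)\quad(L\ge1).
\end{equation}
Put $f^*(r)=\sup_{r'\le r}r'f'(r'^2)$. We define an odd function $F$ by
\[ F(k)=\sum_{j\ge0}(-1)^jf\big(\Phi(\Gamma^jk)\big)\qquad(\xi>0), \]
and set $w=F/\xi$ and $M=F(k_1)+F(k_2)+F(k_3)$. For a smooth solution on $[0,T]$, symmetrization gives
\begin{equation}\label{increment}
\langle wu,u\rangle\big|_0^T=\tfrac i3\Lambda_M(u,u,u).
\end{equation}
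The purpose of the construction is the last estimate in

\begin{lemma}\label{weights}
Uniformly in $L$, we have
\[ |k|f'(|k|^2)\les w\les|k|^{-1}f(|k|^2),\qquad|\nabla F|+|k||\nabla w|\les f^*(|k|). \]
On ordered triples, with $\gamma=\sup\{f^*(r)/r:\,|k_3|\le r\le|k_1|\}$,
\begin{equation}\label{Mbound}
|M|\les|k_3|f^*(|k_1|),\qquad|M|\les\gamma\,(|R|+|D|).
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi>0$. By Proposition \ref{geometry} c), $F(k)$ is the integral of $f'$ over the union of the non-overlapping intervals $[\Phi(\Gamma^{2j+1}k),\Phi(\Gamma^{2j}k)]$. This set lies in $[0,\Phi(k)]$, and by telescoping its measure is $\phi(k)$. Termwise differentiation gives $|\nabla F|\les f^*(|k|)$. These facts prove the bounds on $w$ for $\xi\gtrsim|k|$. For $\xi\ll|k|$ the series has two terms, so that $w=|k|\int_0^1f'(\Phi-z\phi)\,\mathrm dz$, and the bounds follow again.

The first estimate in \eqref{Mbound} is the mean value theorem. For the second, note that $k+\Gamma k$ is elliptic for hyperbolic $k$, so that
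\[ F(k)+F(\Gamma k)=f(\Phi(k))=F(k+\Gamma k). \]
Thus $M=0$ on $\Zc$. Write $N=|k_1|$ and $K=|k_3|$. By Proposition \ref{geometry} a), it suffices to show $|M|\les\gamma\zeta Kd$. If $d\gtrsim N$, this follows from
\begin{equation}\label{Mzeta}
M=\xi_1\big(w(k_1)-w(k_2)\big)+\xi_3\big(w(k_3)-w(k_2)\big).
\end{equation}
If $d\ll N$, then $\zeta\sim1$, and for $K\sim N$ the Lipschitz bound on $F$ suffices.

It remains to treat $K,d\ll N$, say with $\xi_1>0$. Then $k_1$ and $k_2$ are within $O(r)$ of $\Pi$, where $r=K+d$. The function
\[ F_0:=F-f\circ\phi=f(\phi+\phi\circ\Gamma)-f(\phi)-F\circ\Gamma \]
has gradient $O(\gamma r)$ in this region. We have $M=M'+O(\gamma|R|)$ with
\[ M'=f(\phi(k_1))-f(\phi(k_1)+\phi(k_3))+F_0(k_1)-F_0(k_1+k_3)+F(k_3). \]
For $\dist(k_1,\Pi),|k_3|\les r$, the function $M'$ has Lipschitz constant $O(\gamma r)$. It vanishes on $\Zc$ and for $k_3=0$. Hence $|M'|\les\gamma(K+d)\min(K,d)\les\gamma Kd$.
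\end{proof}

From now on, let $\sigma\ge\frac12$, and let $u$ be an $H^\infty$-solution on $J=[0,T]$ with $2+\sup_J\|u\|_{H^\sigma}\le B$. Implicit constants may depend on $\sigma$ and may contain a fixed power of $B$. We choose $N_0=C_0B^{C_0}$, with $C_0$ large compared with all these constants, and assume
\[ T\le N_0^{-10}. \]
The goal of this section is

\begin{prop}\label{smoothing}
For all dyadic $K\le N^{19/20}$, the quantity
\[ \Mc(N,K)=\sup_{h\in\R}\int_J\!\int\rho[u_N](t,x+h)\,\rho[u_K](t,x)\ \mathrm dx\,\mathrm dt \]
satisfies
\begin{equation}\label{boot}
\Mc(N,K)\le N^{-2\sigma-1+1.98\beta}K^{-1}(1+K^2N^{-2\alpha}).
\end{equation}
\end{prop}

Since $u$ is smooth, the supremum over $N,K$ of the quotient of the two sides is continuous in $T$ and vanishes at $T=0$. We may therefore assume \eqref{boot} and prove it with a factor $\frac12$. For $N<N_0$ this is immediate from $\Mc(N,K)\les TN^{-2\sigma}$.

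\subsection{Short-time bounds}

We write $\Lc u_N=\mathfrak f_N+\mathfrak r_N$. For $N<N_0$ let $\mathfrak r_N=0$. For $N\ge N_0$ let
\[ \mathfrak f_N=-P_N\partial_x\sum_{N'\sim N}\ \sum_{K\le N'^{19/20}}T_\pi(u_{N'},u_K), \]
with the symbols of Lemma \ref{split}. By the choice of $\ell$ there, \eqref{boot} gives
\begin{equation}\label{ellM}
\ell\,\Mc(N,K)\les N^{-2\sigma-1+1.98\beta}.
\end{equation}
So \eqref{split1} yields $\|\mathfrak f_N\|_{L^2(J\times\R^2)}\lea N^{\nu-\sigma-\beta/100}$. For $N<N_0$ the same bound follows from $\|P_N(u^2)\|_{L^2_{xy}}\les N^{1/2-\sigma}$ and the smallness of $T$. Consequently
\[ G(t):=1+\sum_NN^{\sigma-\nu}\|\mathfrak f_N(t)\|_{L^2}\qquad\text{satisfies}\qquad\|G\|_{L^2(J)}\les1 . \]
Let $\mathrm d\mu=G\,\mathrm dt$. We call an interval $I\subset J$ \emph{$N$-admissible} if $\mu(I)\le N^{-\nu}$. Then $|I|\le N^{-\nu}$, and $J$ is a union of $O(N^\nu)$ such intervals.

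\begin{lemma}\label{short}
If $I$ is $N$-admissible, then $\|u_N\|_{V^2(I)}\les N^{-\sigma}$. The Duhamel integral of $\mathfrak r_N$ on $I$ has $V^2(I)$-norm $\les N^{-\sigma-1/100}$.
\end{lemma}

\begin{proof}
Let $A$ be the supremum of $N^\sigma\|u_N\|_{V^2(I)}$ over all $N$ and all $N$-admissible $I\subset[0,T']$. It is continuous in $T'$, and $A\les1$ at $T'=0$. By definition, $\|\mathfrak f_N\|_{L^1(I;L^2)}\le N^{-\sigma}$.

We estimate $\mathfrak r_N$ by (F3), noting that the derivative has symbol $O(\zeta N)$. If the larger input frequency is $\sim N$, then \eqref{split2} gives $N^{-\sigma-1/100}A^2$ after summation in $K$. If both inputs have frequency $\sim N'\gg N$, we cut $I$ into $O((N'/N)^\nu)$ admissible intervals and apply Proposition \ref{trilinear} c). This gives
\[ \sum_{N'\gg N}N\,(N'/N)^{\nu+\frac5{16}}N'^{-\frac7{12}-2\sigma+C\eps}A^2\les N^{-\sigma-\frac1{13}}A^2 . \]
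Hence $A\les1+N_0^{-1/100}A^2$, and $A\les1$ follows by continuity.
\end{proof}

Let $K\le N$ and $|m|\le1$. Suppose that $v_2,v_3$ have frequencies $\sim N,K$, and $V^p$-norms $\les N^{-\sigma},K^{-\sigma}$ on every $N$-admissible interval. Applying Lemma \ref{strichartz} on $O(N^\nu)$ intervals, we get
\begin{equation}\label{product}
\|T_m(v_2,v_3)\|_{L^2(J\times\R^2)}\les\begin{cases}N^{-\sigma-\frac15},&K\ll N,\\ N^{-2\sigma+\frac12-\frac1{13}},&K\sim N.\end{cases}
\end{equation}
In particular,
\begin{equation}\label{forcing}
\sum_{N_2,N_3}\|P_N(u_{N_2}u_{N_3})\|_{L^2}\les N^{-\sigma-\frac1{13}},\qquad\|\Lc u_N\|_{L^2}\les N^{1-\sigma-\frac1{13}} .
\end{equation}
These bounds will be used with an integration by parts in time. For $|m|\le1$ and $v_3$ of frequency $\les K$, it gives
\begin{equation}\label{normalform}
|\Lambda_{mR}(v_1,v_2,v_3)|\les K\prod_j\|v_j\|_{L^\infty L^2}+\sum_j|\Lambda_m(\ldots,\Lc v_j,\ldots)| .
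\end{equation}

\subsection{Almost conservation of the flux}

Fix $N\ge N_0$ and $K\le N^{19/20}$. In the definition of $\Wc_\pm$ take
\[ V=N^{1-2\eps},\qquad\lambda=KN^{-2\eps},\qquad\lambda'=\lambda^2 . \]
We treat two cases at once:
\[ \begin{array}{llll}\text{slow case (sign $+$, for $K\ge N^{2\eps}$):}&L=K,&L_+=V/100,&\sigma'=\frac12;\\[2pt]\text{fast case (sign $-$):}&L=N,&L_+=N^{3/2},&\sigma'=\sigma.\end{array} \]
For a dyadic number $N'$ let
\[ [v]_{N'}^2=\sup_{W\in\Wc_\pm}\int_J\!\int\big(|W_t-VW_x|+\max(V,N')W_x\big)\rho[v]\ \mathrm dx\,\mathrm dt . \]

\begin{lemma}\label{almost}
In both cases, $L\,[u_L]_L^2\lea E:=L^{1-2\sigma'}\big(L^\beta+L^2L_+^{-2\alpha}\big)$.
\end{lemma}

\begin{proof}
Let $F,w,M$ belong to the second profile in \eqref{profiles}, and let $L_-=LN^{-\eps}$. Let $\chi$ be a smooth radial cutoff that equals $1$ for $L_-\le|k|\le L_+$ and is supported in $L_-/2\le|k|\le2L_+$. Put
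\[ a=\chi\sqrt w,\qquad\widetilde F=\chi^2F,\qquad\widetilde M=\sum_j\widetilde F(k_j),\qquad H=\Hc(au)+E . \]
Call $N'$ \emph{active} if $L_-/8\le N'\le8L_+$. Then $u_{N'}$ is slow or fast, respectively. With $a_{N'}^2=N'f'(N'^2)\le L^2/N'$, Lemma \ref{weights} gives, for $|k|\sim N'$,
\[ |a|+L|\nabla a|\lea a_{N'},\qquad a\gtrsim a_{N'}\ \text{ where }\chi=1 . \]

We claim that, for active $N'$,
\begin{equation}\label{active}
a_{N'}^2[u_{N'}]_{N'}^2\lea H .
\end{equation}
The functions $W_x$ and $|W_t-VW_x|$ are nonnegative and have $x$-frequency at most $L$. They are therefore dominated by their convolutions with $\omega_L$. By Lemma \ref{commutator} and translation invariance, multipliers that are Lipschitz at scale $L$ act boundedly on both parts of the flux. This proves \eqref{active} if $\chi=1$ on the support of $P_{N'}$. If $N'\sim L_-$, the claim is trivial, since $f'(N'^2)\les N^{-200}$. If $N'\sim L_+$, Lemmas \ref{flux} and \ref{short} bound the left-hand side by $L^2N'^{\nu-1-2\sigma'}\les E$, up to $N^{C\eps}$.

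We have $\|au\|_{L^\infty L^2}^2\lea E$. In view of \eqref{flux1} and \eqref{active}, it thus suffices to prove, for $W\in\Wc_\pm$,
\begin{equation}\label{error}
\Big|\iint W\,au\cdot a\partial_x(u^2)\Big|\lea E+(EH)^{\frac12} .
\end{equation}
The integral equals $-\iint u^2\,[\partial_xa,W]au-i\iint Wu^2\,\widetilde Fu$. We symmetrize the second term and decompose it into dyadic pieces with $N_1\ge N_2\ge N_3$. Only pieces with an active $N_l$ contribute. We attach $W$ to such a factor, to be chosen below, and set $v_l=Wu_{N_l}$ and $v_j=u_{N_j}$ for $j\ne l$. The piece then becomes a constant multiple of
\[ \Lambda_{\widetilde M}(v_1,v_2,v_3)+\iint[W,\widetilde F]u_{N_l}\prod_{j\ne l}u_{N_j}. \]
By Lemma \ref{commutator}, \eqref{active}, and \eqref{forcing}, both kinds of commutators at an active frequency $N'$ contribute
\[ \lea N'a_{N'}(LN')^{-\frac12}H^{\frac12}N'^{-\sigma'}\lea(EH)^{\frac12}. \]
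It remains to estimate $\Lambda_{\widetilde M}$. By Lemma \ref{flux}, $\|v_j\|_{V^p}\les N_j^{-\sigma}$ on $N_j$-admissible intervals. Also $\rho[v_j]\le\rho[u_{N_j}]$.

\smallskip
(i) \underline{$N_1\ge L_+/8$}: Choose any active $N_l$. We treat the three terms of $\widetilde M$ separately, using $|\widetilde F(k_j)|\lea\zeta L^2$ and $|\nabla\widetilde F|\lea L$. In each term we apply Lemma \ref{split} to $v_3$ and a high-frequency factor that does not carry $\widetilde F$. By \eqref{split2}, summed over $O(N_1^\nu)$ intervals, the part with $1-\pi$ is $\lea L^2N_1^{\nu-1-2\sigma'}$.

For the part with $\pi$ we use \eqref{split1} and \eqref{ellM}. If $\widetilde F$ acts on $v_3$, we also use $\omega_\ell\le(1+\ell/L)\,\omega_{\min(\ell,L)}$ and Lemma \ref{commutator}. Since $\ell\le N_1^\alpha$, both parts are
\[ \lea L^2(1+N_1^\alpha/L)^{\frac12}N_1^{\nu-1-2\sigma'}\les N_1^{1-2\sigma'-\beta}\big(1+L^2N_1^{-2\alpha}\big). \]
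The dyadic sum is $\lea E$.

\smallskip
(ii) \underline{$N_1<L_+/8$}: Now $N_1$ is active, and there are $O(\log^2N)$ pieces. We may replace $\widetilde M$ by $M$, since the difference is $O(N^{-100})$. Choose $l=3$ if $N_3\ge L$, and $l=1$ otherwise.

(ii.1) \underline{$|R|\le|D|$}: By \eqref{Mbound}, $|M|\les\min(LN_3,|D|)\le(LN_3|D|)^{1/2}$. Proposition \ref{trilinear} a) gives the contribution
\[ \lea N_1^\nu(LN_3)^{\frac12}N_1^{-2\sigma'}N_3^{-\frac12}\lea L^{1-2\sigma'+\beta}\le E . \]

(ii.2) \underline{$|R|>|D|$}: Here $M=mR$ with $|m|\les\gamma\les1$, and we apply \eqref{normalform}. We have $\Lc v_l=W\Lc u_{N_l}+[\Lc,W]u_{N_l}$. By \eqref{product} and \eqref{forcing}, all terms without this commutator are $\les N_1^{1-2\sigma'}\lea E$.

The function $[\phi,W]u_{N_l}$ is $N_l$ times an integrable superposition of products of translates of $W_x$ and $u_{N_l}$. Furthermore, $|W_t|+N_lW_x\les\varkappa^2L^2$. In the slow case this holds with $\varkappa=1$, because $VW_x\le W_t$. In the fast case it holds with $\varkappa=1+(N_l/L)^{1/2}\les N_l^{1/6}$. By \eqref{active},
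\[ \|[\Lc,W]u_{N_l}\|_{L^2}\lea\varkappa La_{N_l}^{-1}H^{\frac12}, \]
and $La_{N_l}^{-1}=N_l^{1/2}$ for $N_l\ge L$. We estimate the other two factors by \eqref{product}.
\begin{itemize}
\item If $N_3\ge L$, then $\gamma\les L/N_3$, so $\gamma\varkappa\les1$. We obtain $N_3^{1/2}N_1^{1/2-2\sigma'}H^{1/2}$.
\item If $N_3<L\ll N_1$, we obtain $N_1^{1/6}N_1^{1/2}N_1^{-\sigma'-1/5}H^{1/2}$.
\item If $N_3<L$ and $N_1\les L$, then $\varkappa\les1$ and $\gamma\les a_{N_1}^2/N_1$. We obtain $LN_1^{-1/2-\sigma'}H^{1/2}$.
\end{itemize}
Each of these is $\lea L^{1/2-\sigma'}H^{1/2}\le(EH)^{1/2}$. This proves \eqref{error}.
\end{proof}

We can now close the bootstrap.

\begin{proof}[Proof of Proposition \ref{smoothing}]
Let $\varrho_-=1_J\rho[u_N](t,x+h)$ and
\[ \varrho_+=1_J\big(\rho[u_K]+K^{-4}\rho[\Lc u_K]\big)+K^{-2}\delta_0(t)\rho[u_K(0)] . \]
Apply the fundamental theorem of calculus on $J\cap[t-K^{-2},t]$, and use the localization in $x$-frequency. This gives $\rho[u_K]\lea\Omega*\varrho_+$ on $J\times\R$. By Lemma \ref{almost}, \eqref{forcing}, and $W_t\les K^2$,
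\[ \sup_{\Wc_+}\int W_t\,\mathrm d\varrho_+\lea K^{-1}(K^\beta+K^2N^{-2\alpha}),\qquad\sup_{\Wc_-}\int W_x\,\mathrm d\varrho_-\lea N^{-1-2\sigma+\beta}. \]
For $K<N^{2\eps}$ the first bound is trivial. Since $K^\beta\le N^{0.95\beta}$, Lemma \ref{chain} yields
\[ \Mc(N,K)\lea N^{-2\sigma-1+1.95\beta}K^{-1}(1+K^2N^{-2\alpha}). \]
As $\eps\ll\beta$ and $N\ge N_0$, this improves \eqref{boot} by a factor $\frac12$.
\end{proof}

\section{Polynomial growth bounds and global well-posedness}

\subsection{The key estimate}

We keep the assumptions on $u$, $B$, and $T$. All estimates of Section 4.2 are now unconditional.

\begin{prop}\label{key}
Let $\sigma\le s\le\sigma+\beta$, and let $w\sim|k|^{2s}$ belong to the first profile in \eqref{profiles}. Then $\big|\langle wu,u\rangle|_0^T\big|\le CB^C$.
\end{prop}

\begin{proof}
Consider a dyadic piece of \eqref{increment} with $N=N_1\ge N_2\ge N_3=K$, and divide $M$ by $N^{2s-1}$. By Lemma \ref{weights}, we then have $|M|\les|R|+|D|\les NK$ and $|\nabla M|\les N$. Since $\beta\ll\delta$, it suffices to show, for $N\gg1$, that
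\begin{equation}\label{goal}
|\Lambda_M(u_{N_1},u_{N_2},u_{N_3})|\lea N^{1-2\sigma+\beta-\delta/2}.
\end{equation}

(i) \underline{First reductions}: For $K\le N^{1/6}$, \eqref{goal} follows from \eqref{product}. Let $K>N^{1/6}$ and split
\[ M=\frac{MD^2}{D^2+R^2+N^2}+\frac{MR^2}{D^2+R^2+N^2}+\frac{MN^2}{D^2+R^2+N^2}. \]
The third term is $O(N)$ and the second is $O(|R|)$. By \eqref{product}, \eqref{forcing}, and \eqref{normalform}, they contribute $\les N^{1-2\sigma-1/13}$. Write the first term as $(NK)^{1/2}m$. Since $|\nabla R|+|\nabla D|\les N$,
\[ |m|\les(NK)^{-\frac12}|D|\les|D|^{\frac12},\qquad|\nabla m|\les N^{\frac12}. \]
It remains to prove
\begin{equation}\label{goal2}
|\Lambda_m(N_1^\sigma u_{N_1},N_2^\sigma u_{N_2},N_3^\sigma u_{N_3})|\lea N^{\nu-\delta/2}.
\end{equation}
By Proposition \ref{trilinear} a), each of the $O(N^\nu)$ admissible intervals contributes $\lea1$. So only a small power has to be gained.

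Cut $J$ into intervals $I$ of length $\tau=N^{-\nu}$ and one shorter interval. Call $I$ \emph{good} if $|I|=\tau$ and $\int_IG^2\le N^{2\delta}\tau$. The other intervals have total length $\les N^{-2\delta}$, hence total $\mu$-measure $\les N^{-\delta}$. They contribute $\lea N^{\nu-\delta}$.

Decompose each factor by a smooth partition of unity in $c(k)$ at scale $N^{1-\delta}$. Consider the terms in which the three indices differ by at most $10$. On their supports $K\sim N$ and $|D|\les N^{2-\delta}$, so $|m|\les N^{-\delta/2}|D|^{1/2}$. Their sum therefore satisfies \eqref{goal2}.

There are $O(N^{3\delta})$ other terms. Fix one, with factors $U_1,U_2,U_3$. For a suitable $V$, one factor $U_+$ is slow and another factor $U_-$ is fast, where now $\lambda=(N\tau)^{-1}$ and $\lambda'=\tau^{-1}$. We show that the good intervals contribute $\lea N^{\nu-4\delta}$ to this term.

\smallskip
(ii) \underline{Localization in space}: A good interval $I$ is a union of $O(N^\delta)$ admissible ones. By Lemma \ref{short}, we can write $U_j=\widetilde U_j+h_j$ on $I$ with
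\[ \|h_j\|_{V^2(I)}\les N^{\delta-\frac1{600}},\qquad\|\widetilde U_j\|_{V^2(I)}+\tau^{\frac12}\|\Lc\widetilde U_j\|_{L^2(I\times\R^2)}\les N^\delta . \]
Terms containing some $h_j$ contribute $\lea N^{3\delta-1/600}$ on $I$.

Let $\chi$ be a real Schwartz function with compact Fourier support and $\int\chi^3=1$. Put $\chi_z(x)=\chi(\lambda x-z)$. Then
\[ \int_\R\Lambda_m(\chi_z\widetilde U_1,\chi_z\widetilde U_2,\chi_z\widetilde U_3)\,\mathrm dz=\Lambda_{\overline m}(\widetilde U_1,\widetilde U_2,\widetilde U_3), \]
where $\overline m$ is an average of translates of $m$ by $O(\lambda)$. Since $|m-\overline m|\les N^\beta$, \eqref{L4} shows that replacing $m$ by $\overline m$ costs $\lea N^{\beta+3\delta}\tau^{1/2}N^{1/6}\le N^{-1/13}$. Set
\[ x_j(z)=\tau^{-\frac12}\|\chi_z\widetilde U_j\|_{L^2(I\times\R^2)},\qquad y_j(z)=x_j(z)+\tau^{\frac12}\|\Lc(\chi_z\widetilde U_j)\|_{L^2(I\times\R^2)} . \]
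The commutator $[\phi,\chi_z]$ has size $N\lambda=\tau^{-1}$, also in square mean over $z$. So $\|y_j\|_{L^2_z\cap L^\infty_z}\les N^\delta$. The function $\chi_z\widetilde U_j$ has $L^\infty L^2$-norm $\les(x_jy_j)^{1/2}$ and $V^1$-norm $\les y_j$, hence $V^2$-norm $\les x_j^{1/4}y_j^{3/4}$. Proposition \ref{trilinear} a) and H\"older's inequality bound the integral over $z$ by $N^{3\delta}(\int x_+^2x_-^2\,\mathrm dz)^{1/8}$, up to $N^{C\eps}$.

Returning from $\widetilde U_\pm$ to $U_\pm$, we find that the total contribution of $I$ is
\begin{equation}\label{local}
\lea N^{4\delta}\big(S_I+N^{-\frac1{300}}\big)^{\frac18},\qquad S_I=\tau^{-2}\int\prod_\pm\|\chi_zU_\pm\|_{L^2(I\times\R^2)}^2\,\mathrm dz\les1 .
\end{equation}

\smallskip
(iii) \underline{Separation of the two waves}: Cut $J$ into $O(N^{\nu-1/100})$ intervals $J'$ with $\mu(J')\le N^{1/100-\nu}$. We claim that $\Hc(U_\pm)\les1$ on each $J'$.

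Write $U_\pm=L^\sigma au$, where $L\in\{N_1,N_2,N_3\}$ and $a$ is real, even, and supported in $|k|\sim L$, with $|a|\le1$ and $|\nabla a|\les N^\delta/L$. We symmetrize the last term of \eqref{flux1} as in the proof of Lemma \ref{almost}, attaching $W$ to a factor of frequency $\sim L$. By \eqref{crude}, the commutators contribute $\lea|J'|N^\delta\lambda L^{1/2}\les1$. At frequencies $\les N$ the operator $[\Lc,W]$ has norm $\les\tau^{-1}$, so $W$ is bounded on $V^2$ on $N$-admissible intervals.

Consider a piece with frequencies $\sim N',N',K'$, where $N'\gtrsim L$. By \eqref{Mzeta} with $a^2$ in place of $w$, its multiplier is $O(L^{2\sigma}N^\delta\zeta K')$. On an $N$-admissible interval, Proposition \ref{trilinear} c) bounds it by
\[ \lea(N'/L)^\nu L^{2\sigma}N^\delta K'^{\frac12}N'^{-\frac7{12}-2\sigma}(N'/K')^{\frac5{16}}\les N^\delta N'^{-\frac1{12}} . \]
Since $L>N^{1/6}$, the dyadic sum is $\lea N^{\delta-1/72}$. As $J'$ consists of $O(N^{1/100})$ admissible intervals, the claim follows.

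Now apply Lemma \ref{chain} to $\varrho_\pm=1_{J'}\rho[U_\pm]$. Inverting $b$ gives $\int W_x\,\mathrm d\varrho_\pm\les N^{C\delta-1}$ for $W\in\Wc_\pm$, and hence also $\int W_t\,\mathrm d\varrho_+\les N^{C\delta}$. We obtain
\[ \sum_{I\subset J'}S_I\les N\int\Omega*\varrho_+\,\mathrm d\varrho_-\les N^{C\delta}. \]
Only $O(N^{\nu-1/100})$ intervals $I$ are not contained in some $J'$. Hence $\sum_IS_I\les N^{\nu-1/100+C\delta}$. By H\"older's inequality, the sum of \eqref{local} over all good $I$ is $\lea N^{\nu+4\delta-1/2400}\le N^{\nu-4\delta}$. This proves \eqref{goal2}.
\end{proof}

\subsection{Proofs of the main results}

We use Schippa's local theory \cite[Theorem 1.1]{Schippa}: for $s>\frac32$, solutions with $H^\infty$-data exist in $H^\infty$ for a time depending only on $\|u_0\|_{H^s}$, and the solution map extends uniquely and continuously to $H^s$, with values in $C([0,T],H^s)$.

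\begin{proof}[Proof of Theorem \ref{apriori}]
We prove the estimate for $s\le\frac12+j\beta$ by induction on $j$. The case $j=0$ is trivial. For the inductive step let $\sigma=\max(\frac12,s-\beta)$ and $B=2+\sup_{[0,T]}\|u\|_{H^\sigma}$. By hypothesis, $B$ obeys a bound of the asserted form.

Cut $[0,T]$ into at most $1+CB^CT$ intervals of length at most $N_0^{-10}$, and apply Proposition \ref{key} on each. By mass conservation and $w\sim|k|^{2s}$,
\[ \sup_{[0,T]}\|u\|_{H^s}^2\le C\|u_0\|_{H^s}^2+C(1+T)B^C . \]
This completes the induction. For $s>\frac32$, the estimate extends by continuous dependence to $H^s$-solutions on compact subintervals of their lifespan. The continuation criterion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GWP}]
By \eqref{GN} and mass conservation, the energy is at least
\[ \tfrac12\big(1-\|u_0\|_{L^2}/\|Q\|_{L^2}\big)\big\||\nabla|^{\frac12}u(t)\big\|_{L^2}^2 . \]
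So $u$ is bounded in $H^{1/2}$ throughout its lifespan. Theorem \ref{apriori} gives existence and the polynomial bound for all $t\ge0$. The symmetry $(t,x)\mapsto(-t,-x)$ covers negative times. Continuous dependence follows by iterating the local theory.
\end{proof}

\begin{rem}
Theorem \ref{apriori} also holds for $\frac12\le s\le\frac32$. By compactness, data in this range with $\|u_0\|_{L^2}<\|Q\|_{L^2}$ have a global distributional solution with polynomially bounded $H^s$-norm. We do not claim uniqueness there, because the cancellation in Lemma \ref{weights} is lost for differences of solutions. We have made no attempt to optimize $\gamma(s)$.
\end{rem}

\end{document}
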